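\documentclass[twoside,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\gf}{\mathsf{g}}
\newcommand{\ha}{\hat a}
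\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qn}[1]{\{#1\}}

\begin{document}
\title[Shifted $6j$-Symbols and Volumes of $3$-Manifolds]{Shifted $6j$-Symbols and Volumes of $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the lower bound predicted by the Chen--Yang volume conjecture, up to the insertion of one of finitely many fixed links, for every orientable hyperbolic $3$-manifold of finite volume with cusps or compact geodesic boundary. Equivalently, the Reshetikhin--Turaev functional on the skein module of the double of such a manifold grows at least at the exponential rate given by the volume. The proof rests on an exact duality between state sums of quantum $6j$-symbols and convergent state integrals. We deduce a similar bound for the colored Jones polynomials of every hyperbolic knot.
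\end{abstract}

\maketitle

\section*{Introduction}

A $6j$-symbol with large arguments remembers the shape of a tetrahedron. This was noticed by Wigner and made precise by Ponzano and Regge \cite{PR}. Quantum $6j$-symbols can be summed over a triangulation, which gives the Turaev--Viro invariants of $3$-manifolds \cite{TV}. The cyclic $6j$-symbols and the modified $6j$-symbols of Geer, Patureau-Mirand and Turaev give in the same way invariants of links in $3$-manifolds, see \cite{Ka1}, \cite{BB}, \cite{GPT}. Since the work of Kashaev \cite{Ka2}, a central question about such state sums has been whether they remember the geometry of the whole manifold.

For the Turaev--Viro invariants, this question is the conjecture of Chen and Yang \cite{CY}. Let $M$ be a compact oriented $3$-manifold with non-empty boundary which is hyperbolic, with cusps or geodesic boundary. The invariant $TV_r(M)$ at the root of unity $e^{2\pi i/r}$, with $r$ odd, is conjectured to grow like $\exp(r\Vol(M)/2\pi)$. Up to normalization, $TV_r(M)$ is the Reshetikhin--Turaev invariant $RT_r(DM)$ of the double of $M$, see \cite{Ro}, \cite{BP}. The conjecture and its version for closed manifolds are known for special families, see for instance \cite{Oh}, \cite{DKY}, \cite{BDKY}, \cite{Sh}, \cite{MWYY}, \cite{MWY}. Yang \cite{Ya} treated arbitrary triangulations by inserting in $DM$ a link whose colors are close to $r/2$. This replaces the hyperbolic metric by a cone metric with small cone angles.

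Our purpose is to obtain the volume of the complete metric, for every $M$, with links that do not depend on $r$. We prove that there are framed links $\gamma_1,\dots,\gamma_N$ in $DM$ and a constant $C$ such that
\begin{equation}\label{E:intro}
\max_{1\le i\le N}|RT_r(DM,\gamma_i)|\ \ge\ r^{-C}\exp\Big(\frac{r}{2\pi}\Vol(M)\Big)
\end{equation}
for all large odd $r$ (Theorem \ref{T:main} and Corollary \ref{C:main}). All components of these links carry the fundamental representation. The inequality has an intrinsic meaning. The invariant $RT_r$ evaluates the elements of the Kauffman bracket skein module of $DM$, which is finite dimensional, and \eqref{E:intro} bounds from below the norm of this functional. We also obtain a bound for the colored Jones polynomials of any hyperbolic knot, again with auxiliary links (Theorem \ref{T:knots}).

This falls short of the Chen--Yang conjecture itself in two respects. We do not show that the empty link alone suffices in \eqref{E:intro}, and we prove no upper bound.

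The state sum is exponentially smaller than its largest terms, and we do not try to follow the cancellations. We show instead that the state sums with inserted links are paired with certain integrals, that the total pairing is a sum of residues of polynomial size, and that each integral is at most $r^C\exp(-r\Vol(M)/2\pi)$. The last estimate is a consequence of convexity. It uses a geometric triangulation of $M$, which exists by a recent theorem of Ge \cite{Ge}.

Several ideas come from earlier work. State integrals that decay at the rate of the volume were introduced by Andersen and Kashaev \cite{AK}. Our integrals are variants of those of Liu, Ming, Sun, Wu and Yang \cite{L1}, \cite{L2}, who proved such decay for their invariants. The pairing is modeled on the twisted period relations of Cho and Matsumoto \cite{CM} and on the quadratic relations of Garoufalidis and Zagier \cite{GZ}. Curves act on $6j$-symbols by difference operators as in \cite{MP}, \cite{DS}. The importance of reflections of colors for cancellations in state sums is known, see for instance \cite{MWYY}.

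\section{Quantum $6j$-symbols and skeins}\label{S:6j}

Our conventions for colored trivalent graphs are those of \cite{KL}. Let $\F=\Q(A)$ and set
$$[m]=\frac{A^{2m}-A^{-2m}}{A^2-A^{-2}},\qquad [m]!=[1][2]\cdots[m].$$
A fraction having the factorial of a negative integer in its denominator is understood to be zero.

Consider a tetrahedron $\Delta$ with faces numbered $1,2,3,4$, and write $ij$ for the edge shared by the faces $i$ and $j$. For $j=1,2,3$, the \emph{$j$-th quadrilateral} consists of the four edges other than $j4$ and its opposite. Given a vector $a=(a_e)\in\C^6$ indexed by the edges, let $T_i=T_i(a)$ be half the sum of its entries on the $i$-th face, and let $Q_j=Q_j(a)$ be half the sum on the $j$-th quadrilateral. The twelve differences $Q_j-T_i$ are, in some order, the numbers $T_i-a_e$, where $e$ is a side of the $i$-th face.

Let $\Lat$ be the lattice of all $a\in\Z^6$ with integral $T_1,\dots,T_4$. Since $a_{12}=T_1+T_2-Q_3$, and so on, $\Lat$ is identified with the set of integers $T_1,\dots,T_4,Q_1,Q_2,Q_3$ such that $\sum T_i=\sum Q_j$. The \emph{depth} of $a\in\Lat$ is the least of the twelve differences, and a \emph{coloring} is a vector of non-negative depth. Up to normalization, the quantum $6j$-symbol of a coloring is the Racah sum
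$$
R(a)=\sum_{z\in\Z}\rho(a,z),\qquad
\rho(a,z)=\frac{(-1)^z[z+1]!}{\prod_{i=1}^4[z-T_i]!\,\prod_{j=1}^3[Q_j-z]!}.
$$

Let $\Gamma\subset\partial\Delta=S^2\subset S^3$ be the graph dual to the $1$-skeleton of $\Delta$. Its vertices are the faces of $\Delta$. Let $H$ be the exterior of $\Gamma$ in $S^3$ and let $\Sk$ be the Kauffman bracket skein module of $H$ over $\F$. For $s\in\Sk$, denote by $\langle s\rangle_a$ the bracket of the union of $s$ with the graph $\Gamma$ colored by $a$, and set
$$
R_s(a)=\langle s\rangle_a\ \prod_e[a_e]!\ \Big/\prod_{i,j}[Q_j-T_i]!.
$$
The formula for the tetrahedral graph \cite{KL}, \cite{MV} says that $R_\emptyset=R$. We write
$$\ha_e=a_e+1,\qquad X_e=A^{\ha_e}.$$
Adding to $s$ a meridian of the edge $e$ multiplies $R_s$ by $-X_e^2-X_e^{-2}$.

A \emph{step} along a triangle $\tau$ of $\Gamma$ is a vector $\varepsilon\in\Lat$ with entries $\pm1$ on the edges of $\tau$ and $0$ elsewhere. The steps generate $\Lat$. If $f$ is a vertex of $\tau$ with edges $e,e'$ in $\tau$ and third edge $e''$, set
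$$
\nu_{f,\varepsilon}=\Big[\tfrac12\big(\varepsilon_e\ha_e+\varepsilon_{e'}\ha_{e'}-\varepsilon_e\varepsilon_{e'}\ha_{e''}+1\big)\Big].
$$
Let $c\subset\partial H$ be the boundary of the region of $S^2\cap H$ corresponding to $\tau$. For $k\in\{0,1\}^3$, let $c_k$ be obtained from $c$ by $k_e$ Dehn twists about the meridian of each edge $e$ of $\tau$.

\begin{lemma}\label{L:curve}
For a suitable direction of the twists, for all $s\in\Sk$ and all colorings $a$ of positive depth,
\begin{equation}\label{E:curve}
R_{c_k\cup s}(a)=\sum_{\varepsilon}\ \prod_{e\subset\tau}\frac{(-AX_e^{2\varepsilon_e})^{k_e}}{[\varepsilon_e\ha_e]}\ \prod_{f\in\tau}\nu_{f,\varepsilon}\ \cdot R_s(a+\varepsilon),
\end{equation}
where $\varepsilon$ runs over the eight steps along $\tau$.
\end{lemma}

\begin{proof}
We use the fusion rules of \cite{KL}, \cite{MV}. Fusing $c$ with an edge $e$ gives the color $a_e+1$ with coefficient $1$ and the color $a_e-1$ with coefficient $-[a_e]/[a_e+1]$. A Dehn twist multiplies these terms by the ratio $-AX_e^{\pm2}$ of the twist coefficients. Removing the small triangle created at a vertex $f$ gives the factor
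$$
1,\qquad \frac{[T_f-a_e]}{[a_{e'}]},\qquad -\frac{[T_f+1][T_f-a_{e''}]}{[a_e][a_{e'}]}
$$
for $(\varepsilon_e,\varepsilon_{e'})=(+,+)$, $(+,-)$, $(-,-)$, respectively. Passing from $\langle s\rangle_a$ to $R_s(a)$ yields \eqref{E:curve}.
\end{proof}

\section{Shifted $6j$-symbols}\label{S:shifted}

By a \emph{wall bracket} we mean an element of $\F[X_e^{\pm1}]$ of the form
$$
\Big[\tfrac12(\pm\ha_e\pm\ha_{e'}\pm\ha_{e''}+l)\Big]\quad(l\text{ odd}),
\qquad\text{or}\qquad[\ha_e+l]\quad(l\in\Z),
$$
where $e,e',e''$ are the sides of a face. Let $\OO$ be the ring obtained from $\F[X_e^{\pm1}]$ by inverting all wall brackets.

We consider $\F$-valued functions defined on all sufficiently deep colorings, and identify two functions if they agree on all sufficiently deep colorings. These functions form an $\OO$-module. A vector $\delta\in\Lat$ acts on it, and on $\OO$, by the shift $(S_\delta f)(a)=f(a+\delta)$.

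\begin{definition}
The \emph{module of shifted $6j$-symbols} is the $\OO$-module $\FF$ generated by the functions $S_\delta R$ with $\delta\in\Lat$.
\end{definition}

To study $\FF$ we look inside the Racah sum. In this section and in Section \ref{S:dual}, put $Q_4=-2$ and $U=A^{4z}$. For $L\ge0$, set
$$
p_L(z)=\prod_{i=1}^4[z-T_i+L],\qquad q_L(z)=\prod_{j=1}^4[Q_j-z+L],
$$
$$
\rho_L(z)=\frac{(-1)^{z+L}[z+1-L]!}{\prod_{i=1}^4[z-T_i+L]!\,\prod_{j=1}^3[Q_j-z+L]!}.
$$
Then $\rho_0=\rho$, and for deep colorings and all $z\in\Z$,
\begin{equation}\label{E:rho}
\rho_{L-1}=p_Lq_L\,\rho_L,\qquad p_L(z+1)\rho_L(z+1)=q_L(z)\rho_L(z).
\end{equation}
Let $\EE_L$ be the $\OO$-module of products $P\rho_L$, where $P$ is a Laurent polynomial in $U$ with exponents between $-4L$ and $4L$. The increasing union $\EE$ of these modules is stable under the shifts $S_\delta$ and under the shift $Z:z\mapsto z+1$. Summation over $z$ is an $\OO$-linear map $\Sigma$ on $\EE$ which commutes with the $S_\delta$ and satisfies $\Sigma Z=\Sigma$.

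\begin{lemma}\label{L:basis}
The module $\EE_L$ has the basis $P_t\rho_L$, $0\le t\le 8L$, where
$$
P_t=\prod_{l=0}^{t-1}[z-T_1+L-l]\prod_{l=0}^{8L-t-1}[Q_1-z+L-l].
$$
Each $\Sigma(P_t\rho_L)$ is a shift of $R$. Consequently, $\Sigma(\EE)=\FF$.
\end{lemma}

\begin{proof}
Evaluation at the points $z=T_1-L+t'$, $0\le t'\le 8L$, identifies the polynomials $P$ with $\OO^{8L+1}$, because the Vandermonde determinant is a unit. The value of $P_t$ is zero for $t'<t$. For $t'=t$ it is $[t]!$ times a product of wall brackets. This proves the first claim. After the substitution $z\mapsto z+L$, the function $P_t\rho_L$ is the Racah summand with parameters $T_1-2L+t$, $T_2-2L$, $T_3-2L$, $T_4-2L$ and $Q_1-8L+t$, $Q_2$, $Q_3$.
\end{proof}

\begin{lemma}\label{L:proj}
The $\OO$-module $\FF$ is finitely generated and projective, of rank at least $2$.
\end{lemma}

\begin{proof}
Let $L\ge2$ and $P\rho_L\in\EE_L$. The resultant of $q_L(z)$ with $p_L(z)$, or with $p_L(z-1)$, is a unit times a product of wall brackets. Hence there is a Laurent polynomial $P'$ in $U$ such that
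$$
P'(z+1)q_L(z)\equiv P(z)\ \bmod p_L(z),\qquad -P'(z)p_L(z)\equiv P(z)\ \bmod q_L(z).
$$
Reducing modulo $p_L(z-1)q_L(z)$, we may assume that the exponents of $P'$ lie between $-4$ and $4$. By \eqref{E:rho}, $P\rho_L-(Z-1)(P'p_L\rho_L)$ belongs to $\EE_{L-1}$. Thus $\FF=\Sigma(\EE_1)$ is finitely generated.

The Fitting ideals of $\FF$ are stable under shifts. Distinct monomials in the $X_e$ are eigenvectors of the shifts with distinct characters, so that a non-zero ideal stable under shifts contains a monomial. Each Fitting ideal is therefore $0$ or $\OO$, and $\FF$ is projective.

Suppose that the rank is less than $2$. Let $\delta$ increase $Q_1$ by one and decrease $Q_2$ by one. Then $R$ and $S_\delta R$ satisfy a non-trivial linear relation with Laurent polynomial coefficients. Fix a large value $m$ of $Q_1-T_1$, and let the five numbers $T_1-T_i$ and $Q_j-Q_1$, with $2\le i\le4$ and $2\le j\le 3$, run over the non-negative integers. With $q=A^4$, the quotient $R(a)/\rho(a,T_1)$ is the terminating balanced series
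$$
{}_4\phi_3\left(\begin{matrix}q^{-m},\ q^{T_1-Q_2},\ q^{T_1-Q_3},\ q^{T_1+2}\\ q^{T_1-T_2+1},\ q^{T_1-T_3+1},\ q^{T_1-T_4+1}\end{matrix};\,q,\,q\right).
$$
This is the Askey--Wilson polynomial of degree $m$, and $S_\delta R$ gives in the same way the polynomial of degree $m+1$ with the same parameters, see \cite{AW}. By Zariski density, our relation holds between these two polynomials for generic parameters and argument. For large $m$ its coefficients are not both zero, and their degrees do not depend on $m$. This is impossible, since consecutive orthogonal polynomials are coprime.
\end{proof}

\section{Reflections of colors}\label{S:refl}

For each edge $e$, define commuting involutions of the $\F$-algebra $\OO$ by
$$
w_e:X_e\mapsto-X_e^{-1},\qquad \sigma_e:X_e\mapsto-X_e,
$$
the other variables being fixed. We let $w_e$ act on $\Lat$ by changing the sign of the $e$-th entry, and we let $\sigma_e$ act trivially. A product of several $w_e$ is called a \emph{reflection}. All reflections fix the point
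$$o:\qquad A=1,\quad X_e=i\ \text{ for all }e.$$
We say that a rational function of $A$ and the $X_e$ is \emph{normalized} if it is regular at $o$ and takes the value $1$ there. The value at $o$ of $(A^2-A^{-2})\nu_{f,\varepsilon}$ is $2i$ for all $f$ and $\varepsilon$. Therefore a quotient of two such brackets, possibly shifted or reflected, is normalized.

Let $\Sk_0$ be the smallest subspace of $\Sk$ which contains the empty link and is stable under adding meridians and the curves $c_k$. The determinant of the eight equations \eqref{E:curve} is a unit of $\OO$. Hence $\FF$ is generated over $\OO$ by the functions $R_s$ with $s\in\Sk_0$.

\begin{lemma}\label{L:rank}
The rank of $\Sk$ over the polynomial ring $\PP$ in the six meridians is at most $2$.
\end{lemma}

\begin{proof}
The four disks $S^2\cap H$ cut $H$ into two balls. Let $\Sk_{\le d}$ be spanned by the links meeting these disks in at most $2d$ points. By fusion in each disk,
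$$
\dim\Sk_{\le d}\le\sum_{n_1+\dots+n_4\le2d}h(n)^2,
$$
where $h(n)$ is the dimension of the skein space of a ball with four points colored by $n_1,\dots,n_4$. Each meridian meets two of the disks once, and so each monomial in the meridians has a multidegree $n$. The multidegree determines the difference of the exponents in each of the three pairs of opposite edges, as well as the sum $t$ of the three smaller exponents. There are $\binom{t+2}{2}$ monomials of this multidegree, if there are any. A basis for the skein space of the ball is given by the crossingless diagrams. These correspond to the monomials in which one specified smaller exponent is zero. So $h(n)=t+1$ and $h(n)^2\le2\binom{t+2}{2}$. It follows that $\dim\Sk_{\le d}\le2\dim\PP_{\le d}$. Three elements of $\Sk_{\le d_0}$ independent over $\PP$ would give $3\dim\PP_{\le d-d_0}\le2\dim\PP_{\le d}$, which fails for large $d$.
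\end{proof}

For a face $f$ of $\Delta$, set
\begin{equation}\label{E:phi}
\phi_f(a)=\frac{(-1)^{T_f}}{[T_f+1]!}\prod_{e\subset f}[T_f-a_e]!,\qquad \Phi_\Delta=\prod_f\phi_f.
\end{equation}
The shifts act on the free module $\OO\Phi_\Delta$ of rank one. We let $w_e$ and $\sigma_e$ act on this module by fixing its generator.

\begin{proposition}\label{P:weyl}
The group generated by the $w_e$ and $\sigma_e$ acts semilinearly on $\FF$, fixing $R_s$ for every $s\in\Sk_0$. This action has the following properties.
\begin{enumerate}
\item Each $\sigma_e$ commutes with $S_\delta$ for all $\delta\in(2\Z)^6$.
\item For any reflection $w$ and any $\delta\in\Lat$, we have $wS_\delta w^{-1}=\kappa_{w,\delta}S_{w\delta}$, where $\kappa_{w,\delta}$ is a normalized unit of $\OO$.
\item On $\FF\otimes_\OO\FF\otimes_\OO\OO\Phi_\Delta$ we have $wS_\delta w^{-1}=S_{w\delta}$.
\end{enumerate}
\end{proposition}

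\begin{proof}
The group fixes the image of $\PP$ in $\OO$, and therefore acts on $\OO\otimes_\PP\Sk_0$ through the first factor. This module maps onto $\FF$. By Lemmas \ref{L:proj} and \ref{L:rank}, the kernel is the torsion submodule. It is preserved by the group, and so the action descends to $\FF$.

Apply an element $g$ of the group to \eqref{E:curve}. The left-hand side is fixed, while $g$ sends $X_e^{2\varepsilon_e}$ and $[\varepsilon_e\ha_e]$ to the same expressions for $g\varepsilon$. Solving the eight equations, we obtain
\begin{equation}\label{E:kappa}
gS_\varepsilon g^{-1}=\prod_{f\in\tau}\frac{\nu_{f,g\varepsilon}}{g(\nu_{f,\varepsilon})}\cdot S_{g\varepsilon}.
\end{equation}
This proves (2) for steps and hence for all $\delta$. For $g=\sigma_e$, the factor in \eqref{E:kappa} is a sign depending only on $\tau$. Twice a basis vector of $\Z^6$ is a sum of two steps along the same triangle, and (1) follows.

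Finally, \eqref{E:phi} gives $S_\varepsilon\phi_f/\phi_f=\nu_{f,\varepsilon}^2/N_{f,\varepsilon}$, where
$$
N_{f,\varepsilon}=-\prod_{\pm}\Big[\tfrac12\big(\varepsilon_e\ha_e+\varepsilon_{e'}\ha_{e'}\pm\ha_{e''}+1\big)\Big].
$$
Since $w(N_{f,\varepsilon})=N_{f,w\varepsilon}$, on $\OO\Phi_\Delta$ we have $wS_\varepsilon w^{-1}=\kappa_{w,\varepsilon}^{-2}S_{w\varepsilon}$. This proves (3) for steps and hence for all $\delta$.
\end{proof}

Note for later use that the ratios $S_\varepsilon\phi_f/\phi_f$ are normalized and are fixed by all $\sigma_e$.

\section{Duality}\label{S:dual}

Introduce a second summation variable $u$ and put $V=A^{4u}$. Let $\Aa$ be obtained from $\OO[V^{\pm1}]$ by inverting all $1-A^{4(u-T_i+l)}$ and $1-A^{4(u-Q_j+l)}$, where $1\le i,j\le4$ and $l\in\Z$. The ratio of any shift of $\rho(a,u)$ to $\rho(a,u)$ is a unit of $\Aa$. Thus the $S_\delta$ and the shift $Z:u\mapsto u+1$ act on the free module $\Aa\rho^{-1}$ generated by a symbol $\rho^{-1}$. Set
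$$\GG=\Aa\rho^{-1}\big/(Z-1)\Aa\rho^{-1}.$$
The elements of $\GG$ will serve as integrands.

\begin{lemma}\label{L:m}
There is an element
$$m_\Delta=\sum_\delta S_\delta R\otimes g_\delta\rho^{-1}\ \in\ \FF\otimes_\OO\GG$$
invariant under all shifts by $\Lat$. Here the sum is finite, the functions $g_\delta\in\Aa$ are regular at the point $(o,\,V=-i)$, and the sum of their values at this point is $4i$.
\end{lemma}

\begin{proof}
Let the shifts of $\Lat\times\Z$ act diagonally on $\EE\otimes_\OO\Aa\rho^{-1}$. They fix $V/U$. Consider the fraction
$$\theta=\frac{\rho\otimes\rho^{-1}}{1-V/U}.$$
If a shift $S$ multiplies $\rho$ by the rational function $h(U)$, then
$$(S-1)\theta=\frac{h(U)/h(V)-1}{1-V/U}\ \rho\otimes\rho^{-1}.$$
The numerator vanishes at $U=V$, and division by $1-V/U$ does not enlarge the range of the exponents of $U$. So $(S-1)\theta\in\EE\otimes_\OO\Aa\rho^{-1}$.

Define $m_\Delta$ as the image of $(Z-1)\theta$ under the tensor product of $\Sigma$ with the projection to $\GG$. This map annihilates the image of $Z-1$. Since
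$$(S_\delta-1)(Z-1)\theta=(Z-1)(S_\delta-1)\theta,$$
the element $m_\Delta$ is invariant.

For $S=Z$ we have $h=q_0/p_1$, so that $(Z-1)\theta\in\EE_1\otimes\Aa\rho^{-1}$. We expand it in the basis of Lemma \ref{L:basis} with $L=1$. After removal of the powers of $A^2-A^{-2}$, the polynomials $P_t$ specialize at $o$ to non-zero multiples of $U^{-4}(U+1)^t(U-1)^{8-t}$. These are linearly independent, and hence the coefficients of the expansion are regular at $(o,\,V=-i)$. Each quotient $P_t/(p_1q_1)$ equals $1$ at $(o,\,U=-i)$. The sum of the values of the coefficients is therefore the value of $Uh'(U)/h(U)$ at this point. At $o$ we have $h=(U-1)^4/(U+1)^4$, and this value is $4i$.
\end{proof}

The construction just used has an analogue in several variables, which is a version of the classical Bezoutian.

\begin{lemma}\label{L:koszul}
Let $d_1,\dots,d_n,D_1,\dots,D_n$ be commuting operators on a vector space with subspaces $\MM_0\subset\dots\subset\MM_n$. Assume that $d_i\MM_p\subset\MM_p$, that $D_i\MM_p\subset\MM_{p+1}$ for $p<n$, and that the Koszul complex of $d_1,\dots,d_n$ on each $\MM_p$ is exact in positive degrees. If $m\in\MM_0$ and $D_im\in\sum_jd_j\MM_1$ for all $i$, then
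$$
D_1\cdots D_n\,m\ \in\ d_1\cdots d_n\MM_n+\sum_{i=1}^nd_iD_i\MM_{n-1}.
$$
\end{lemma}

\begin{proof}
Tensor with two exterior algebras, each on $n$ generators. Let $D$ be the differential built from the $D_i$ which raises the first degree. Let $d$ be the Koszul differential which lowers the second degree. They commute. Starting from $\omega_0=m$, choose elements $\omega_p$ of bidegree $(p,p)$, with coefficients in $\MM_p$, such that $d\omega_{p+1}=D\omega_p$. This is possible for $p=0$ by assumption, and for $p>0$ because $dD\omega_p=D^2\omega_{p-1}=0$.

Write $\omega^{I,J}$ for the components and $\mathbf p=\{1,\dots,p\}$. One component of the equation $d\omega_{p+1}=D\omega_p$, with $I=\mathbf p\cup\{p+1\}$, reads
$$
\sum_{j>p}\pm d_j\,\omega^{I,\mathbf p\cup\{j\}}=\sum_{i\le p+1}\pm D_i\,\omega^{I\setminus\{i\},\mathbf p}.
$$
Apply $d_1\cdots d_pD_{p+2}\cdots D_n$ to it. The terms with $j>p+1$ or $i\le p$ land in $\sum_id_iD_i\MM_{n-1}$. Modulo this subspace,
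$$
d_1\cdots d_pD_{p+1}\cdots D_n\,\omega^{\mathbf p,\mathbf p}\equiv\pm\,d_1\cdots d_{p+1}D_{p+2}\cdots D_n\,\omega^{I,I}.
$$
The lemma follows by combining these congruences for $p=0,\dots,n-1$.
\end{proof}

\section{Hyperbolic tetrahedra}\label{S:tet}

Let $\alpha=(\alpha_e)$ be six positive numbers whose sum at each vertex of $\Delta$ is at most $\pi$. They are the dihedral angles of a unique hyperbolic tetrahedron \cite{BaB}. A vertex is ideal if the sum is $\pi$; otherwise it is hyperideal and we truncate it. The volume $\vol(\alpha)$ is positive and continuous, and it tends to the volume of the regular ideal octahedron as $\alpha\to0$. When all vertices are hyperideal, the Schl\"afli formula says that $-2\,\partial\vol/\partial\alpha_e$ is the length of $e$. See \cite{LY} for these facts.

Let $\Lambda$ be the Lobachevsky function, extended holomorphically to the strip $0<\re x<\pi$, so that $\Lambda'(x)=-\log(2\sin x)$. Put
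$$F_\vartheta(\eta)=\re\Lambda(\vartheta+i\eta),\qquad \eta\in\R.$$
We have $F_{\pi/2}=0$. For $0<\vartheta<\pi/2$, the function $F_\vartheta$ is even, positive and strictly convex, with derivative $\arg\sin(\vartheta+i\eta)$. For $|\varphi|\le\pi/2-\vartheta$, let
$$
v(\vartheta,\varphi)=\tfrac12\big(\Lambda(2\vartheta)+\Lambda(\tfrac\pi2-\vartheta+\varphi)+\Lambda(\tfrac\pi2-\vartheta-\varphi)\big).
$$
This is half the volume of an ideal tetrahedron, and so $v$ is concave. We have $v(\vartheta,0)=\Lambda(\vartheta)$, and $\partial v/\partial\varphi=-\eta$ at $\varphi=\arg\sin(\vartheta+i\eta)$. Hence
\begin{equation}\label{E:legendre}
F_\vartheta(\eta)=\max_\varphi\big(v(\vartheta,\varphi)+\varphi\eta\big).
\end{equation}
For $0<\xi<\pi/2$, $\ell\in\R^6$ and $x\in\R$, write $t_i=T_i(\ell)$, $q_j=Q_j(\ell)$ for $j\le3$, $q_4=0$, and set
$$
W_\xi(\ell,x)=\sum_{i=1}^4F_\xi(x-t_i)+\sum_{j=1}^4F_{\pi/2-\xi}(q_j-x).
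$$
The eight arguments determine $(\ell,x)$. Therefore $W_\xi(\ell,x)\ge c\,(|\ell|+|x|)$ for some $c>0$.

The next lemma is a form of the volume formula of Murakami and Ushijima \cite{MU}; compare \cite{L1}. We give a direct proof. The cross-ratio identities in it are of the kind studied in \cite{Ru}.

\begin{lemma}\label{L:convex}
For every $\alpha$ as above there is $\xi\in(0,\pi/2)$ such that
\begin{equation}\label{E:convex}
W_\xi(\ell,x)\ge\vol(\alpha)+\tfrac12\sum_e\alpha_e\ell_e\qquad\text{for all }\ell\in\R^6,\ x\in\R.
\end{equation}
\end{lemma}

\begin{proof}
Assume first that all vertices are hyperideal. Consider the real numbers $\varphi_1,\dots,\varphi_4,\psi_1,\dots,\psi_4$ such that, identically in $\ell$ and $x$,
\begin{equation}\label{E:tilt}
\sum_i\varphi_i(x-t_i)+\sum_j\psi_j(q_j-x)=\tfrac12\sum_e\alpha_e\ell_e.
\end{equation}
This means that $\sum\varphi_i=\sum\psi_j$, that $\alpha_{12}=\psi_1+\psi_2-\varphi_1-\varphi_2$, and similarly for the other edges. A solution exists and is unique up to adding the same constant to all eight numbers. Put $\beta_i=\psi_i-\varphi_i$. Then
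$$
-2\beta_4=\alpha_{12}+\alpha_{13}+\alpha_{23},\qquad 2\beta_1=\alpha_{12}+\alpha_{13}-\alpha_{23},
$$
and there are similar formulas for $\beta_2,\beta_3$. By symmetry, each of the sixteen differences $\psi_j-\varphi_i$ is half a signed sum of the angles at a vertex. Thus $|\psi_j-\varphi_i|<\pi/2$.

The solutions $(\varphi,\psi)$ and the numbers $\xi$ with $|\varphi_i|\le\pi/2-\xi$ and $|\psi_j|\le\xi$ form a convex polygon. It has interior points: if $\max\varphi_i=-\min\varphi_i$, then $\max|\varphi_i|+\max|\psi_j|=\max|\psi_j-\varphi_i|<\pi/2$. Let $\mathcal V(\alpha)$ be the maximum on this polygon of
\begin{equation}\label{E:eight}
\sum_iv(\xi,\varphi_i)+\sum_jv(\tfrac\pi2-\xi,\psi_j).
\end{equation}
The function \eqref{E:eight} is positive in the interior and vanishes if $\xi=0$ or $\xi=\pi/2$. At any other boundary point, some of the eight ideal tetrahedra have one zero angle and none has two, so that the inward derivative is $+\infty$. The maximum is therefore attained at an interior point $(\xi,\varphi,\psi)$. By \eqref{E:legendre} and \eqref{E:tilt}, inequality \eqref{E:convex} holds for this $\xi$ with $\mathcal V(\alpha)$ in place of $\vol(\alpha)$. We show that these two numbers are equal.

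At the maximum, the sum of the derivatives of \eqref{E:eight} in the $\varphi_i$ and $\psi_j$ is zero. So there is a unique $(\ell,x)$ for which these derivatives are $t_i-x$ and $x-q_j$. Put $\zeta=\xi+ix$, $s_k=\sin(\zeta-it_k)$ and $c_k=\cos(\zeta-iq_k)$. Then $\arg s_k=\varphi_k$ and $\arg c_k=\psi_k$. The vanishing of the derivative in $\xi$ says that $\prod|s_k|=\prod|c_k|$. Hence $\zeta$ is a root of
$$
P(y)=\prod_k\cos(y-iq_k)-\prod_k\sin(y-it_k).
$$
The terms with $e^{\pm4iy}$ cancel, and $P$ is real on the imaginary axis. Consequently $P(y)$ is a constant multiple of $\sin(y-\zeta)\sin(y+\bar\zeta)$. Set $M_{kj}=\cosh(q_j-t_k)$. Evaluating $P$ at $it_k$ and at $\pi/2+iq_j$, we see that $|s_k|^2$ and $|c_j|^2$ are, up to one common factor, the products of the entries in the $k$-th row and in the $j$-th column of $M$. Also,
$$|s_kc_k|\cos\beta_k=\re(s_k\bar c_k)=\tfrac12M_{kk}\sin2\xi.$$
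These formulas give
\begin{equation}\label{E:cross}
\frac{\cos\beta_1\cos\beta_4}{\cos\beta_2\cos\beta_3}=\frac{M_{23}M_{32}}{M_{14}M_{41}}.
\end{equation}
In the truncation triangle with angles $\alpha_{12},\alpha_{13},\alpha_{23}$, let $h$ be the length of the side lying in the face $1$. By the half-side formula, the left-hand side of \eqref{E:cross} is $\tanh^2(h/2)$. So \eqref{E:cross} can be rewritten as
$$
\cosh h=\frac{\cosh\ell_{12}\cosh\ell_{13}+\cosh\ell_{14}}{\sinh\ell_{12}\sinh\ell_{13}}.
$$
This is the cosine rule for a right-angled hexagon. The same holds for all twelve sides of the truncation triangles. It follows that the $\ell_e$ have one sign and that the $|\ell_e|$ are the edge lengths of the tetrahedron. The inequality $W_\xi\ge\mathcal V(\alpha)+\frac12\sum\alpha_e\ell_e$ is an equality at $(\ell,x)$ and holds at $(-\ell,-x)$. As $W_\xi$ is even, the sign is positive.

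The function $\mathcal V$ is concave, and by \eqref{E:tilt} it has the supergradient $-\ell/2$ at $\alpha$. By the Schl\"afli formula, $\mathcal V-\vol$ is constant. The definition of $\mathcal V$ makes sense in a neighborhood of $\alpha=0$, and $\mathcal V(0)=8\Lambda(\pi/4)$ by symmetry and concavity. This is the volume of the regular ideal octahedron, and so $\mathcal V=\vol$.

If some vertices are ideal, apply the result to $(1-\epsilon)\alpha$ and let $\epsilon\to0$. At $(\ell,x)=0$, inequality \eqref{E:convex} bounds $\Lambda(\xi)+\Lambda(\pi/2-\xi)$ away from zero. Hence the numbers $\xi$ have a limit point in $(0,\pi/2)$, for which \eqref{E:convex} holds.
\end{proof}

\section{Three-manifold invariants}\label{S:3man}

\subsection{Angle structures}
Let $M$ be a compact connected oriented $3$-manifold with non-empty boundary, and let $\T$ be an ideal triangulation of $M$. An \emph{angle structure} $\alpha$ on $\T$ provides each tetrahedron $\Delta$ with angles $\alpha_\Delta$ as in Section \ref{S:tet}, in such a way that the angles around each edge of $\T$ add up to $2\pi$. Its volume is $\Vol(\alpha)=\sum_\Delta\vol(\alpha_\Delta)$.

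We call $M$ \emph{hyperbolic} if, after removal of the boundary tori, it has a complete hyperbolic metric of finite volume with totally geodesic (possibly empty) boundary. Ge proved that such a manifold has an ideal triangulation by non-degenerate hyperbolic tetrahedra with ideal or truncated vertices which realizes this metric. Taking their dihedral angles, we obtain the following statement.

\begin{proposition}[\cite{Ge}]\label{P:Ge}
Every hyperbolic $M$ has an ideal triangulation carrying an angle structure of volume $\Vol(M)$.
\end{proposition}

\subsection{The state sum}
For odd $r$, we specialize $A$ to $e^{\pi i/r}$, so that $[m]=\sin(2\pi m/r)/\sin(2\pi/r)$. Any non-zero element of $\F$ has, for large $r$, a value whose modulus lies between two fixed powers of $r$.

For a framed link $\gamma$ in a closed oriented $3$-manifold $N$, let $RT_r(N,\gamma)$ be the $SO(3)$ Reshetikhin--Turaev invariant at this value of $A$, as constructed in \cite{BHMV}. It satisfies the Kauffman relations in $\gamma$. Thus $RT_r(N,x)$ is defined, for large $r$, for every element $x$ of the skein module $\Sk(N)$ over $\F$.

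We recall the state sum for the double $DM$. Let $M_0$ be the complement in $M$ of a neighborhood of the edges of $\T$. The double of $M_0$ is a union of copies of $S^3$ minus four balls, one for each tetrahedron, glued along spheres corresponding to the faces. The meridians of the edges of $\T$ form a link in $\partial M_0$, which meets each piece in the graph $\Gamma$ with its vertices removed. Surgery on this link, framed by $\partial M_0$, yields $DM$. In particular, $DM$ contains a copy of $H$ for each tetrahedron, and a family $s=(s_\Delta)$ of elements of $\Sk$ defines an element of $\Sk(DM)$.

An \emph{even state} assigns a color $c_e\in\{0,2,\dots,r-3\}$ to each edge of $\T$. It is \emph{admissible} if $c_e\le T_f\le r-2$ for each face $f$ and each side $e$ of $f$. Set
$$
J_s(c)=\Phi(c)\prod_\Delta R_{s_\Delta}(c),\qquad\text{where }\ \Phi=\prod_{f\in\T}\phi_f,
$$
if $c$ is admissible, and $J_s(c)=0$ otherwise. For admissible $c$, this is the product of the brackets $\langle s_\Delta\rangle_c$ divided by the product of the brackets of the theta graphs of the faces. The surgery formula and the rule for cutting along a sphere with three colored points \cite{BHMV} give
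\begin{equation}\label{E:statesum}
RT_r(DM,s)=\lambda_r\sum_{c}\ \prod_e[c_e+1]\ J_s(c),
\end{equation}
compare \cite{Ro}, \cite{BP}, \cite{Ya}. Here $c$ runs over the even states, $\lambda_r$ does not depend on $s$, and $|\lambda_r|$ is a fixed power of $2r^{-1/2}\sin(2\pi/r)$. For the empty link, the sum in \eqref{E:statesum} is the $SO(3)$ Turaev--Viro state sum of $M$.

\subsection{Growth of the invariants}

\begin{theorem}\label{T:main}
Let $\alpha$ be an angle structure on an ideal triangulation of $M$. There are framed links $\gamma_1,\dots,\gamma_N\subset DM$ and a constant $C$ such that for all sufficiently large odd $r$,
$$
\max_{1\le i\le N}|RT_r(DM,\gamma_i)|\ge r^{-C}\exp\Big(\frac r{2\pi}\Vol(\alpha)\Big).
$$
\end{theorem}

Section \ref{S:proof} is devoted to the proof.

By \cite{GJS}, the space $\Sk(DM)$ is finite dimensional over $\F$. Choose a basis, and let $\|RT_r\|$ be the maximum of $|RT_r(DM,x)|$ over the basis vectors $x$. A change of basis alters $\log\|RT_r\|$ by $O(\log r)$. So the exponential growth rate of $\|RT_r\|$ is a topological invariant.

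\begin{corollary}\label{C:main}
If $M$ is hyperbolic, then \eqref{E:intro} holds, and
$$
\liminf_{r\to\infty}\frac{2\pi}{r}\log\|RT_r\|\ \ge\ \Vol(M).
$$
The elements $x\in\Sk(DM)$ with $\limsup\frac{2\pi}r\log|RT_r(DM,x)|<\Vol(M)$ form a proper linear subspace.
\end{corollary}

\begin{proof}
Combine Theorem \ref{T:main} with Proposition \ref{P:Ge} and expand the links $\gamma_i$ in the basis. The set in the last claim is a subspace because the values of elements of $\F$ grow at most polynomially. It does not contain all the $\gamma_i$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Number the edges of $\T$ by $1,\dots,n$. All algebraic constructions below are made over $\F$ and do not depend on $r$. Only finitely many elements and relations are eventually specialized at $A=e^{\pi i/r}$, and $r$ is assumed large enough for all of them. The letter $C$ denotes constants independent of $r$.

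\subsection{The modules of the triangulation}
Let $\OO_\T$ be obtained from $\F[X_1^{\pm1},\dots,X_n^{\pm1}]$ by inverting the wall brackets of all faces and edges. None of these brackets is zero, even when some sides of a face are identified. Each tetrahedron gives a homomorphism $\OO\to\OO_\T$. Extend scalars in $\FF$ and $\GG$ along it, denote the results by $\FF_\Delta$ and $\GG_\Delta$, and set
$$
\JJ=\OO_\T\Phi\otimes\bigotimes_\Delta\FF_\Delta,\qquad
\GG_\T=\OO_\T\Phi^{-1}\otimes\bigotimes_\Delta\GG_\Delta.
$$
The tensor products are over $\OO_\T$. The module $\JJ$ is finitely generated and projective. It is generated by the elements $J_s=\Phi\otimes\bigotimes R_{s_\Delta}$ with all $s_\Delta\in\Sk_0$.

Let $S_e$ be the shift which increases the color of the edge $e$ of $\T$ by $2$. By Lemma \ref{L:m}, the product of $\Phi\otimes\Phi^{-1}$ and of all $m_\Delta$ is an element
$$m_\T\in\JJ\otimes_{\OO_\T}\GG_\T$$
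invariant under $S_1,\dots,S_n$. We let $w_e$ and $\sigma_e$ act on $\JJ$ by fixing $\Phi$ and acting on $\FF_\Delta$ at all edges of $\Delta$ identified with $e$. They fix every $J_s$.

\begin{lemma}\label{L:global}
On $\JJ$, each $\sigma_e$ commutes with all $S_{e'}$. Each $w_e$ commutes with $S_{e'}$ for $e'\ne e$, and $w_eS_ew_e^{-1}=S_e^{-1}$.
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{P:weyl}(1) and the note after its proof. By Proposition \ref{P:weyl}(2) and the same note, each of the other equalities holds up to a normalized factor $\kappa\in\OO_\T$. Every face occurs twice among the faces of the tetrahedra, so that $\Phi^2=\prod_\Delta\Phi_\Delta$. Applying Proposition \ref{P:weyl}(3) to $\JJ\otimes\JJ$, we get $\kappa^2=1$. Since $\kappa$ is normalized, $\kappa=1$.
\end{proof}

Let $\OO^\ev$ and $\JJ^\ev$ be the parts of $\OO_\T$ and $\JJ$ fixed by all $\sigma_e$. The ring $\OO^\ev$ is the localization of $\PP^\ev=\F[X_1^{\pm2},\dots,X_n^{\pm2}]$ at the squares of the wall brackets. The $\OO^\ev$-module $\JJ^\ev$ is projective, stable under the $S_e$, and generated by finitely many $J_s$. Moreover, $\JJ=\OO_\T\otimes_{\OO^\ev}\JJ^\ev$.

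\subsection{Sums}
Let $a\in\{0,1,\dots,r-2\}^n$. Replacing every odd $a_e$ by $r-2-a_e$, we obtain an even state $\bar a$. Let $w_a$ be the product of the $w_e$ with $a_e$ odd. Since $A^r=-1$, the value of $P\in\OO_\T$ at $a$ is the value of $w_aP$ at $\bar a$. For $f=\sum P_sJ_s\in\JJ$ put
\begin{equation}\label{E:ev}
f[a]=\sum P_s(a)J_s(\bar a)=(w_af)(\bar a).
\end{equation}
We must say where this makes sense. Let $\pi_k\in\PP^\ev$ be the product of the squares of all wall brackets with $|l|\le k$. It is invariant under reflections. Call $a$ \emph{$k$-regular} if $\pi_k(a)\ne0$. If $a$ is $k$-regular with $k$ large, then $\bar a$ is far from the boundary of the set of admissible states. So either $\bar a$ and its neighbors are all inadmissible, or they are all admissible and deep. In the second case any given relation in $\JJ$ specializes at these states. Consequently, given finitely many expressions and relations in $\JJ$, there is a $k$ such that \eqref{E:ev} is defined and respects these relations at all $k$-regular points. By Lemma \ref{L:global}, for any given $f$ we may also assume that at such points
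\begin{equation}\label{E:evshift}
(S_ef)[a]=f[a+2\mathbf e],
\end{equation}
where $\mathbf e$ is the $e$-th basis vector of $\Z^n$.

\begin{lemma}\label{L:lattices}
There are $\PP^\ev$-submodules $\LL_0\subset\dots\subset\LL_n$ of $\JJ^\ev$, each generating $\JJ^\ev$ over $\OO^\ev$, with $S_e\LL_p\subset\LL_{p+1}$ for $p<n$, and with the following properties.
\begin{enumerate}
\item For $f\in\LL_n$, formula \eqref{E:ev} extends to a finitely supported function $f[a]$ on $\Z^n$ which depends $\PP^\ev$-linearly on $f$.
\item For $f\in\LL_{n-1}$, equality \eqref{E:evshift} holds for all $a\in\Z^n$.
\item For $f\in\LL_n$ there is $x_f\in\Sk(DM)$, independent of $r$, such that
$$\sum_{a\in\Z^n}(-1)^{a_1+\dots+a_n}f[a]=\lambda_r^{-1}RT_r(DM,x_f).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many $J_s$ generating $\JJ^\ev$, and let $\LL$ be their $\PP^\ev$-span. The $\PP^\ev$-linear relations among them form a finitely generated module. Choose $k\ge4$ so large that generators of this module, and expressions for the $S_eJ_s$ in terms of the chosen $J_s$, are valid at all $k$-regular points.

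Set $\LL_n=\pi_k\LL$. For $f=\pi_k\sum P_sJ_s$ with $P_s\in\PP^\ev$, define $f[a]=\pi_k(a)\sum P_s(a)J_s(\bar a)$ on $\{0,\dots,r-2\}^n$, and $f[a]=0$ elsewhere. This gives (1). Suppose that $\LL_{p+1}=\pi\LL$, where $\pi$ is a product of squares of wall brackets divisible by $\pi_k$. Put $\LL_p=\pi'\LL$, where $\pi'$ is such a product, divisible by $\pi$, and every $S_e\pi'$ is divisible by $\pi$ times the denominators in the expressions for the $S_eJ_s$. Then $S_e\LL_p\subset\LL_{p+1}$. For $f\in\LL_{n-1}$, both sides of \eqref{E:evshift} vanish unless $a$ is a $k$-regular point of $\{0,\dots,r-2\}^n$. This gives (2).

For (3), let $f=PJ_s$ with $P\in\pi_k\PP^\ev$, and group the terms with the same $\bar a=c$. The coefficient of $J_s(c)$ is $\sum_w\operatorname{sign}(w)\,wP$, the sum being over all reflections. It equals $\prod_e(X_e^2-X_e^{-2})$ times a polynomial in the $X_e^2+X_e^{-2}$. The first factor is $(A^2-A^{-2})^n\prod_e[c_e+1]$. The second is produced by adding meridians to $s$. Now use \eqref{E:statesum}.
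\end{proof}

Rename the variables $a_e,X_e$ in $\GG_\T$ as $y_e,Y_e$. On $\JJ^\ev\otimes_\F\GG_\T$, consider the commuting operators
$$
d_e=1-Y_e^2/X_e^2,\qquad D_e=S_e\otimes S_e-1,
$$
and the subspaces $\MM_p=\LL_p\otimes_\F\GG_\T$. The Koszul complex of the $d_e$ resolves the diagonal of $\PP^\ev\otimes_\F\PP^\ev$. Its homology with coefficients in $\MM_p$ is therefore
$$
\Tor^{\PP^\ev}_*(\LL_p,\GG_\T)=\Tor^{\OO^\ev}_*(\JJ^\ev,\GG_\T).
$$
This vanishes in positive degrees and equals $\JJ\otimes_{\OO_\T}\GG_\T$ in degree zero. Lift $m_\T$ to an element $m\in\MM_0$. Since $m_\T$ is invariant, Lemma \ref{L:koszul} applies. We obtain $B\in\MM_n$ and $B_e\in\MM_{n-1}$ such that
\begin{equation}\label{E:bezout}
D_1\cdots D_n\,m=d_1\cdots d_nB+\sum_ed_eD_eB_e.
\end{equation}

\subsection{Integrals}
Write $\qn t=2\sin(2\pi t/r)$. For $0<\re t+\frac12<\frac r2$, define a function $\gf$ (a form of the double sine function) by
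$$
\log\gf(t)=-\frac r4\int_\R\Lambda\Big(\frac{2\pi}r\big(t+\tfrac12+is\big)\Big)\frac{ds}{\cosh^2\pi s}.
$$
Moving the contour past one double pole gives $\gf(t)=\qn t\,\gf(t-1)$. Since $\Lambda''$ is bounded on closed substrips,
\begin{equation}\label{E:g}
\log\gf(t)=-\frac r{2\pi}\Lambda\Big(\frac{2\pi}r\big(t+\tfrac12\big)\Big)+O(1/r),
\end{equation}
uniformly when $\re t/r$ stays in a compact subset of $(0,1/2)$.

For $y\in\C^n$ and $u=(u_\Delta)$, with $T_f,T_i,Q_j$ computed from $y$, set
$$
\Psi(y,u)=\frac{\prod_f\gf(r-2-T_f)\prod_{e\subset f}\gf(T_f-y_e)}
{\prod_\Delta\gf(r-2-u_\Delta)\prod_{i=1}^4\gf(u_\Delta-T_i)\prod_{j=1}^3\gf(Q_j-u_\Delta)}.
$$
Because $\qn{r-t}=-\qn t$, the shifts of $y$ and $u$ multiply $\Psi$ by the same rational functions as they multiply $\Phi\prod_\Delta\rho$. Here $Y_e=e^{\pi i(y_e+1)/r}$ and $V_\Delta=e^{4\pi iu_\Delta/r}$.

Let $\xi_\Delta$ be given by Lemma \ref{L:convex} for the angles $\alpha_\Delta$. Fix a large integer $k_1$, and put $y_0=r/2+k_1$. We work in the region
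\begin{equation}\label{E:region}
y_0\le\re y_e\le y_0+2,\qquad \re u_\Delta=\frac{3r}4+\frac{r\xi_\Delta}{2\pi}.
\end{equation}
Put $\ell_e=2\pi\im y_e/r$, $x_\Delta=2\pi\im u_\Delta/r$, and $W(\ell,x)=\sum_\Delta W_{\xi_\Delta}(\ell,x_\Delta)$. The arguments of $\gf$ in the numerator of $\Psi$ have real part $r/4+O(1)$, and $F_{\pi/2}=0$. Hence \eqref{E:g} gives
$$
|\Psi|^{-1}\le C\exp\Big(-\frac r{2\pi}W(\ell,x)+C(|\ell|+|x|)\Big).
$$
An element of $\GG_\T$ is represented by a rational function $g$ times $\Phi^{-1}\prod\rho^{-1}$. Among the factors of its denominator, only the brackets $[y_e+1+l]$ can vanish at a bounded distance from the region \eqref{E:region}. We take $k_1$ so large that their zeros lie at distance at least $1$ from it, for all of the finitely many $g$ that we use. Then
\begin{equation}\label{E:bound1}
|g\Psi^{-1}|\le r^C\exp\Big(-\frac r{2\pi}W(\ell,x)+C(|\ell|+|x|)\Big).
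\end{equation}
So the integral $I_g(y)=\int g\Psi^{-1}du$ over the vertical lines \eqref{E:region} converges and is holomorphic in $y$. By Cauchy's theorem it depends only on the class of $g$ in $\GG_\T$. The shift $S_e$ acts on it by $y\mapsto y+2\mathbf e$.

Let $b$ be a positive integer. For $h=\sum f\otimes g\in\MM_n$, define
$$
h(a,y)=\prod_e\Big(e^{\pi i(a_e-y_e)}\,(Y_e/X_e)^{2b}\Big)\cdot\sum f[a]\,I_g(y).
$$
The first factor is invariant under simultaneous shifts of $a$ and $y$. Its modulus is $\exp\big((\frac r2-b)\sum\ell_e\big)$. The angles around each edge add up to $2\pi$, and so Lemma \ref{L:convex} gives
$$W(\ell,x)\ge\Vol(\alpha)+\pi\sum_e\ell_e.$$
Therefore
\begin{equation}\label{E:bound2}
\Big(\frac r2-b\Big)\sum_e\ell_e-\frac r{2\pi}W\ \le\ -\frac{r-2b}{2\pi}\Vol(\alpha)-\frac b\pi W.
\end{equation}
Recall that $W\ge c\,(|\ell|+|x|)$. We fix $b$, independent of $r$, so large that the last term of \eqref{E:bound2} dominates the term $C(|\ell|+|x|)$ in \eqref{E:bound1}. Then all the functions $h(a,y)$ that we use decay exponentially in $\im y$.

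For a function $h(a,y)$, put
$$
\mathbb I(h)=\sum_{a\in\Z^n}\ \int_{\re y_1=\dots=\re y_n=y_0}h(a,y)\,dy.
$$
Write $B$ as a finite sum of tensors, and apply Lemma \ref{L:lattices}(3) to their first factors multiplied by $\prod X_e^{-2b}$. Together with \eqref{E:bound1} and \eqref{E:bound2}, this yields finitely many $x_j\in\Sk(DM)$, independent of $r$, such that
\begin{equation}\label{E:upper}
|\mathbb I(B)|\le r^C\exp\Big(-\frac r{2\pi}\Vol(\alpha)\Big)\max_j|RT_r(DM,x_j)|.
\end{equation}

\subsection{Residues}

\begin{lemma}\label{L:res}
We have $\mathbb I(B)=(-r)^n\sum_am(a,a)$, where $a$ runs over the $2^n$ integer points with $y_0<a_e<y_0+2$ for all $e$.
\end{lemma}

\begin{proof}
The operator $d_e$ acts as multiplication by $1-e^{2\pi i(y_e-a_e)/r}$. This function does not vanish on the contour, because $y_0$ is a half-integer. Divide \eqref{E:bezout} by $d_1\cdots d_n$ and apply $\mathbb I$. By Lemma \ref{L:lattices}(2) and a change of the summation index, applying $S_e\otimes S_e$ under $\mathbb I$ amounts to moving the $e$-th contour from $y_0$ to $y_0+2$. In the term containing $D_eB_e$, the factor $d_e$ has cancelled. So there is no pole between the two contours, and this term is zero. On the left-hand side, the difference of the two contours is taken in every variable. It picks up the poles $y_e=a_e$, each with the factor $2\pi i\cdot\operatorname{Res}d_e^{-1}=-r$.
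\end{proof}

\begin{lemma}\label{L:center}
There are numbers $\mu_r$ with $|\mu_r|\ge r^{-C}$ such that $m(a,a)=\mu_r(1+o(1))$ for each of the $2^n$ points of Lemma \ref{L:res}.
\end{lemma}

\begin{proof}
Call a vector \emph{central} if all its entries are $r/2+O(1)$. The points $a$ and $\bar a$ are central. They are $k$-regular for any fixed $k$, and the corresponding values of $(A,X)$ tend to $o$. At $y=a$, the first factor in the definition of $h(a,y)$ is $1$, and the value of $m$ depends only on $m_\T$. By \eqref{E:ev}, Lemma \ref{L:m} and Proposition \ref{P:weyl}(2), it is the product of a factor for each face and a factor for each tetrahedron. The latter is
\begin{equation}\label{E:tetfactor}
\sum_\delta\kappa_{w,\delta}(\bar a)\,R(\bar a+w\delta)\int g_\delta\ \gf(r-2-u)\prod_i\gf(u-T_i)\prod_j\gf(Q_j-u)\,du,
\end{equation}
where $w$ is the reflection induced by $w_a$ and the integrand is computed at $y=a$.

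We use the identities $\qn t!\,\qn{r-1-t}!=(-1)^t\qn{r-1}!=\pm r$, where $\qn t!=\qn1\cdots\qn t$, and the standard estimate $\log\qn t!=-\frac r{2\pi}\Lambda(2\pi t/r)+O(\log r)$ for $0\le t<r/2$. For a central vector of $\Lat$, these identities give
$$
\phi_f=-\frac{\qn1\,\qn{r-2-T_f}!}{\qn{r-1}!}\prod_{e\subset f}\qn{T_f-a_e}!,
$$
$$
R=-\frac{\qn{r-1}!}{\qn1}\sum_z\frac1{\qn{r-2-z}!\,\prod_i\qn{z-T_i}!\,\prod_j\qn{Q_j-z}!}.
$$
In the first formula, the four arguments are $r/4+O(1)$ and their sum is $r-2$. So $\phi_f(\bar a)$ has modulus $r^{O(1)}$, and its values at two central points have ratio $1+o(1)$. By \eqref{E:g}, the four factors of $\Psi$ belonging to $f$ have product $1+o(1)$.

In the second formula all terms of the sum are positive. With $z=3r/4+r\xi/2\pi$, the logarithm of a term is $\frac r{2\pi}\big(4\Lambda(\xi)+4\Lambda(\frac\pi2-\xi)\big)+O(\log r)$. The sum is thus concentrated at $z=7r/8+o(r)$. There the eight arguments are $r/8+o(r)$, and their sum is $r-2$. Hence the values of $R$ at two central points have ratio $1+o(1)$, and
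$$|R|=r^{O(1)}\exp\big(4r\Lambda(\pi/4)/\pi\big).$$
Also $\kappa_{w,\delta}(\bar a)\to1$, since $\kappa_{w,\delta}$ is normalized.

In the integrals in \eqref{E:tetfactor}, move the contour to $u=7r/8+irx/2\pi$, $x\in\R$. No pole is crossed. By \eqref{E:g}, the product of the eight functions $\gf$ equals $\exp(-4rF_{\pi/4}(x)/\pi)$ times a factor which is bounded by $Ce^{C|x|}$ and tends to $2$ as $r\to\infty$ and $x\to0$. The function $F_{\pi/4}$ has a non-degenerate minimum at $x=0$, where $V=-i$. By Laplace's method, the integral equals $(g_\delta(o,-i)+o(1))\,\iota_r$. Here $\iota_r$ depends neither on $a$ nor on $\delta$, and
$$|\iota_r|=r^{O(1)}\exp\big(-4r\Lambda(\pi/4)/\pi\big).$$
By Lemma \ref{L:m}, the expression \eqref{E:tetfactor} is $(4i+o(1))R(\bar a)\iota_r$. The two exponentials cancel, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Lemmas \ref{L:res} and \ref{L:center} show that $|\mathbb I(B)|\ge r^{-C}$ for all large odd $r$. By \eqref{E:upper},
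$$\max_j|RT_r(DM,x_j)|\ge r^{-C}\exp\Big(\frac r{2\pi}\Vol(\alpha)\Big).$$
Each $x_j$ is a finite $\F$-linear combination of framed links, and the values of the coefficients are bounded by a power of $r$. The links occurring in these combinations have the required property.
\end{proof}

\section{Colored Jones polynomials}\label{S:knots}

Let $K\subset S^3$ be a knot with zero framing, and let $\gamma$ be a framed link in its complement. Denote by $\langle K_t\cup\gamma\rangle_r$ the Kauffman bracket at $A=e^{\pi i/r}$ of the link $K\cup\gamma$, where $K$ carries the $t$-th Jones--Wenzl idempotent. Up to a root of unity, this is an unnormalized colored Jones polynomial evaluated at $e^{4\pi i/r}$. In the case of empty $\gamma$, the growth of these numbers was related to the Chen--Yang conjecture in \cite{DKY}.

\begin{theorem}\label{T:knots}
For every hyperbolic knot $K$ there are framed links $\gamma_1,\dots,\gamma_N\subset S^3\setminus K$ and a constant $C$ such that for all sufficiently large odd $r$,
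$$
\max_{1\le i\le N}\ \max_{0\le t\le r-2}|\langle K_t\cup\gamma_i\rangle_r|\ge r^{-C}\exp\Big(\frac r{4\pi}\Vol(S^3\setminus K)\Big).
$$
\end{theorem}

\begin{proof}
Let $M$ be the exterior of $K$. The manifold $DM$ is obtained by $0$-surgery on the connected sum $K'$ of $K$ with its reflection in the decomposing sphere. Let $\gamma$ be one of the links in \eqref{E:intro}, placed in $S^3\setminus K'$. By the surgery formula, $|RT_r(DM,\gamma)|$ is at most $r^C\max_t|\langle K'_t\cup\gamma\rangle_r|$.

Suppose that $\gamma$ meets the sphere in $k$ points. Modulo negligible elements, the skein space of a ball with boundary colors $t,1,\dots,1,t$ has an orthogonal basis $e_{\mathbf t}$ indexed by the paths $\mathbf t=(t_0,\dots,t_k)$ in $\{0,\dots,r-2\}$ with $t_0=t_k=t$ and $t_j=t_{j-1}\pm1$, see \cite{KL}. The norm of $e_{\mathbf t}$ is, up to sign, a product of a bounded number of non-zero quantum integers and their inverses. Cutting along the sphere expresses $\langle K'_t\cup\gamma\rangle_r$ as a sum of at most $2^k$ terms. Each is the product of the evaluations of the two halves on $e_{\mathbf t}$, divided by this norm.

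Choose a crossingless matching of the $k$ points in which each arc joins an ascent of $\mathbf t$ to a descent. Together with one strand of color $t$, it gives a vector whose coefficient on $e_{\mathbf t}$ is again such a product. Let $\beta_j$ be the braid in which the $j$-th point travels once around the first point of color $t$ and the points $1,\dots,j-1$. It is diagonal in our basis, with eigenvalue $A^{\pm2(t_{j-1}+1)-2}$ according to the sign of $t_j-t_{j-1}$. These two numbers differ by at least $1/r$ in modulus. The projector onto $e_{\mathbf t}$ is therefore a polynomial of degree at most one in each $\beta_j$, with coefficients bounded by $r^C$.

Thus the evaluation of the first half on $e_{\mathbf t}$ is a combination, with coefficients bounded by $r^C$, of brackets $\langle K_t\cup\gamma_i\rangle_r$, where the $\gamma_i$ belong to a finite set independent of $r$ and $t$. The same holds for the second half after taking the mirror image, which conjugates the bracket. Hence
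$$|RT_r(DM,\gamma)|\le r^C\max_{i,t}|\langle K_t\cup\gamma_i\rangle_r|^2,$$
and the theorem follows from \eqref{E:intro}.
\end{proof}

\begin{remark}
Theorem \ref{T:main} does not use the results of \cite{Ge}. They serve only to make $\Vol(\alpha)$ equal to $\Vol(M)$. Any angle structure gives exponential growth, at a rate at least equal to its own volume.
\end{remark}

\end{document}
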